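\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Bbf}{\mathbf{B}}
\DeclareMathOperator{\diverg}{div}

\title[Stable minimal hypersurfaces without area bounds]{One-sided curvature estimates and sheeting for stable minimal hypersurfaces without area bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a two-sided stable minimal hypersurface immersed in $\R^{n+1}$, with $n$ arbitrary. We prove a curvature estimate on any intrinsic ball which lies on one side of a hyperplane and whose center is close to that hyperplane. Neither an area bound nor properness is assumed. It follows that, for smooth hypersurfaces, the height threshold in the sheeting theorem of Schoen and Simon does not depend on the number of sheets. It also follows that a complete stable hypersurface in a narrow cone about a hyperplane is flat, which extends a Bernstein theorem of Colding and Minicozzi from sublinear height to small linear height.
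\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

Let $X:M\to\R^{n+1}$ be a smooth minimal immersion of an $n$-dimensional manifold without boundary, where $n\geq 2$. We suppose that it is \emph{two-sided}, with unit normal $\nu$ and second fundamental form $A$. It is \emph{stable} if
\begin{equation}\label{e:stability}
\int_M |A|^2\psi^2\leq \int_M|\nabla\psi|^2
\end{equation}
for every compactly supported Lipschitz function $\psi$. We write $B_r(p)\subset M$ for the open \emph{intrinsic} ball and $X_{n+1}$ for the last coordinate of $X$. Our purpose is to prove the following estimate.

\begin{theorem}[One-sided curvature estimate]\label{t:main}
There are positive constants $\eps_0=\eps_0(n)$ and $C=C(n)$ for which the following is true. Let $X$ be a two-sided stable minimal immersion, and let $B_r(p)$ have compact closure in $M$. If
\[
X_{n+1}\geq 0\ \text{ on } B_r(p)\qquad\text{and}\qquad X_{n+1}(p)\leq \eps_0 r\, ,
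\]
then
\begin{equation}\label{e:main}
X_{n+1}+r|\nabla X_{n+1}|+r^2|A|\leq C X_{n+1}(p)\qquad\text{on } B_{r/2}(p)\, .
\end{equation}
\end{theorem}

Nothing is assumed about the area of $M$, and $X$ need be neither proper nor injective. The statement has the form of the one-sided curvature estimate of Colding and Minicozzi for embedded disks in $\R^3$ (\cite{CM-IV,CM-CY}).

For $n\leq 6$, complete two-sided stable minimal hypersurfaces are flat. This was proved in \cite{dCP,FCS,Pog} for $n=2$, and in \cite{CL}, \cite{CLMS}, \cite{Maz} and \cite{HLW} for $n=3,4,5$ and $6$ respectively. Stability alone then bounds the curvature, and Theorem \ref{t:main} reduces to the Harnack inequality. For $n\geq 7$ there is no such bound, because of the minimal foliations of Bombieri, De Giorgi and Giusti (\cite{BDG}). This is the range in which, to our knowledge, the theorem is new. Our proof is the same in all dimensions and does not use the results just quoted.

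The first consequence is a sheeting theorem whose constants do not depend on the multiplicity. Here $\Bbf_r$ is the open ball of radius $r$ about the origin of $\R^n$.

\begin{theorem}[Sheeting without area bounds]\label{t:sheeting}
There are positive constants $\eps_1=\eps_1(n)$ and $C=C(n)$ for which the following is true. Let $X:M\to \Bbf_1\times\R$ be a proper two-sided stable minimal immersion with $\eps:=\sup_M|X_{n+1}|\leq\eps_1$. Then $X$ maps each component of $X^{-1}(\Bbf_{1/2}\times\R)$ diffeomorphically onto the graph of a function $v:\Bbf_{1/2}\to\R$ with $|Dv|+|D^2v|\leq C\eps$.
\end{theorem}

The second consequence is global. Let $\pi:\R^{n+1}\to\R^n$ be the projection onto the first $n$ coordinates.

\begin{theorem}[Hypersurfaces in narrow cones]\label{t:cones}
There is $\eps_2=\eps_2(n)>0$ for which the following is true. Let $X$ be a complete, connected, two-sided minimal immersion and let $K\geq 0$.
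\begin{itemize}
\item[(i)] If $X$ is stable and $X_{n+1}\geq-\eps_2|X|-K$ on $M$, then $X(M)$ is a hyperplane.
\item[(ii)] If $X$ has finite Morse index and $|X_{n+1}|\leq\eps_2|\pi\circ X|+K$ on $M$, then $X$ is proper and has Euclidean volume growth.
\end{itemize}
\end{theorem}

Some smallness is necessary in (i) when $n\geq7$. Indeed, a leaf of the foliation of \cite{BDG}, multiplied by $\R^{n-7}$, lies in $\{|x_{n+1}|\leq|\pi(x)|\}$ for a suitable choice of coordinates. Stability cannot be dropped from any of Theorems \ref{t:main}, \ref{t:sheeting} and \ref{t:cones}(i), since for $n\geq3$ the catenoid lies in a slab.

\subsection{Comparison with the sheeting theorems of Schoen--Simon and Bellettini}
Schoen and Simon (\cite{SS}) proved that an embedded stable hypersurface in a thin slab is a union of graphs. In their theorem an upper bound for the area is fixed first, and the admissible width of the slab depends on it. The same is true of Wickramasekera's extension \cite{Wic}. Bellettini (\cite{Bel}) treated immersions by a De Giorgi iteration on the tilt. His hypothesis is that an integral of the tilt over the whole hypersurface is small, which a height bound $\eps$ guarantees when $\eps^2$ times the area is small.

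Theorem \ref{t:sheeting} removes this dependence on the area. On the other hand, those works allow a singular set, as do the recent \cite{MX,WZ}, whereas we only treat smooth immersions. We use none of these sheeting theorems.

\subsection{Comparison with the works of Colding and Minicozzi}
In \cite{CM1}, Colding and Minicozzi showed that a properly immersed minimal submanifold whose height over a plane grows sublinearly has Euclidean volume growth. They deduced that stable hypersurfaces of this kind are flat in every dimension. In \cite{CM2} they asked which cones of linear height, if any, still force Euclidean growth. They answered the question for holomorphic curves. For stationary integral varifolds they proved that a small aperture $\eps$ gives growth of order at most $n+O(\eps^2)$, and that Euclidean growth can fail.

Theorem \ref{t:cones} answers their question for two-sided hypersurfaces of finite index. It also extends their Bernstein theorem in three ways: the height may grow linearly, it is bounded from one side only, and properness is not needed.

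\section{Preliminaries and notation}

\subsection{Notation}
The letter $C$ stands for a constant determined by $n$, which may change from line to line. Gradients, Laplacians and integrals refer to the induced metric on $M$, and $|E|$ is the volume of $E\subset M$. The volume of the unit ball of $\R^n$ is $\omega_n$. We write $\|\cdot\|_s$ for the $L^s$ norm and set $2^*:=\frac{2n}{n-2}$.

Theorem \ref{t:main} for $n=2$ follows from the case $n=3$ applied to $M\times\R$. Until that theorem is proved, we therefore work in the following setting.

\begin{assumption}\label{a:main}
We have $n\geq3$, and $X:M\to\R^{n+1}$ is a two-sided stable minimal immersion.
\end{assumption}

The coordinates of $X$ are harmonic. With $X^T$ the tangential part of $X$, and with the appropriate sign convention for $A$,
\begin{equation}\label{e:basic}
\nabla X^T=\mathrm{Id}+(X\cdot\nu)A\, ,\qquad \diverg X^T=n\, ,\qquad \mathrm{Ric}=-A^2\geq-\tfrac{n-1}{n}|A|^2\, .
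\end{equation}
The last inequality holds because $A$ is trace-free. The Sobolev inequality of Michael and Simon (\cite{MS}) gives
\begin{equation}\label{e:sobolev}
\|\psi\|_{2^*}\leq C\|\nabla\psi\|_2
\end{equation}
for all compactly supported $\psi\in W^{1,2}(M)$. Hence, on every open $\Omega\subset M$ with compact closure, the Dirichlet problem for $\Delta$ is uniquely solvable in $W^{1,2}$ and the weak maximum principle holds.

\subsection{Two elementary lemmas}\label{s:elementary}
The next two statements are standard and do not involve stability. The first is an intrinsic form of Allard's theorem (\cite{All}) for smooth immersions. Both are proved in Appendix \ref{s:appendix}.

\begin{lemma}\label{l:allard}
If $B_r(q)$ has compact closure, then $|B_r(q)|\geq\omega_nr^n$. There is $\gamma=\gamma(n)\in(0,\frac14)$ such that, if in addition $|B_r(q)|\leq(1+\gamma)\omega_nr^n$, then $|A|\leq\gamma^{-2}r^{-1}$ on $B_{\gamma r}(q)$.
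\end{lemma}

\begin{lemma}\label{l:harnack}
There is $c_0=c_0(n)>0$ for which the following is true. Suppose that $B_{2r}(q)$ has compact closure and that $|A|\leq r^{-1}$ on it. Let $h=X_{n+1}+c$, with $c$ a constant, be nonnegative on $B_{2r}(q)$, and suppose that $h(q)\leq c_0r$. Then
\[
h+r|\nabla h|+r^2|A|\leq Ch(q)\qquad\text{on }B_r(q)\, .
\]
\end{lemma}

\subsection{Main propagation theorem}
Theorem \ref{t:main} will be obtained by carrying a curvature bound from very small scales, where smoothness provides it, up to the scale $r$. One step of this process is the following statement.

\begin{theorem}[Propagation Theorem]\label{t:propagation}
There are constants $R=R(n)\geq8$ and $\eta=\eta(n)\in(0,1)$ for which the following is true. Let $X$ be as in Assumption \ref{a:main} and suppose that
\begin{itemize}
\item[(i)] $B_R(q)$ has compact closure and $X(q)=0$;
\item[(ii)] $X_{n+1}\geq-\eta$ on $B_R(q)$;
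\item[(iii)] $|A|\leq\frac12$ on $B_4(q)$.
\end{itemize}
Then $|A|\leq\frac14$ on $B_8(q)$.
\end{theorem}

\subsection{Structure of the paper}
In Section \ref{s:separation} we show that a function on a stable ball which has small Dirichlet energy, and which nearly takes only the values $0$ and $1$, is nearly constant. The constants do not depend on the volume of the ball.

Section \ref{s:propagation} proves Theorem \ref{t:propagation} by producing such a function. We put a charge on the sheet through $q$ and divide its potential on $M$ by the Euclidean potential. A Pohozaev identity shows that the quotient is nearly the indicator function of a set with the volume of one sheet. By Section \ref{s:separation} this set nearly fills a large intrinsic ball, and Lemma \ref{l:allard} applies. Every integral in this argument carries the potential or its gradient as a weight, which is why the area of $M$ never appears.

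In Section \ref{s:final} we select a point $q$ near $p$ at which hypothesis (ii) holds at all scales, and deduce the theorems of the introduction.

\section{A separation estimate}\label{s:separation}

\subsection{Main statement}
The following proposition is a local and quantitative counterpart of the theorem of Cao, Shen and Zhu (\cite{CSZ}) that a complete stable hypersurface has only one end. It plays the role which the Poincar\'e inequality of Bombieri and Giusti (\cite{BG}) has for area-minimizing boundaries.

\begin{proposition}\label{p:separation}
There is $a_*=a_*(n)>0$ for which the following is true. Let $X$ be as in Assumption \ref{a:main}, let $B_{2r}(q)$ have compact closure, and let $\varphi\in W^{1,2}(B_{2r}(q))$ take values in $[0,1]$. If
\[
a:=r^{-n}\int_{B_{2r}(q)}\big(r^2|\nabla\varphi|^2+\varphi(1-\varphi)\big)\leq a_*\, ,
\]
then
\[
\min\Big\{\int_{B_r(q)}\varphi\, ,\ \int_{B_r(q)}(1-\varphi)\Big\}\leq Car^n\, .
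\]
\end{proposition}

\subsection{Bochner's formula and stability}
Stability enters the paper only through the next lemma. Testing \eqref{e:stability} with the length of a gradient and applying Bochner's formula is an idea of Schoen and Yau (\cite{SY}).

\begin{lemma}\label{l:bochner}
Let $\Omega\subset M$ be open, let $u\in W^{2,2}_{\mathrm{loc}}(\Omega)$, and let $\zeta$ be Lipschitz with compact support in $\Omega$. Then
\begin{equation}\label{e:bochner}
\big\|\zeta|A||\nabla u|\big\|_2+\big\|\zeta|\nabla u|\big\|_{2^*}\leq C\Big(\|\zeta\Delta u\|_2+\big\||\nabla\zeta||\nabla u|\big\|_2\Big)\, .
\end{equation}
\end{lemma}

\begin{proof}
By approximation we may take $u$ smooth. Set $\alpha:=\|\zeta\nabla^2u\|_2$ and let $\beta$ be the sum in parentheses in \eqref{e:bochner}. Since $|\nabla|\nabla u||\leq|\nabla^2u|$ almost everywhere, \eqref{e:stability} gives
\begin{equation}\label{e:tested}
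\big\|\zeta|A||\nabla u|\big\|_2\leq\big\|\nabla(\zeta|\nabla u|)\big\|_2\leq\alpha+\beta\, .
\end{equation}
Multiplying Bochner's formula by $\zeta^2$ and integrating by parts, we find
\[
\alpha^2=-\int\zeta^2\,\mathrm{Ric}(\nabla u,\nabla u)-2\int\zeta\,\nabla^2u(\nabla u,\nabla\zeta)+\int\zeta^2(\Delta u)^2+2\int\zeta\,\Delta u\,\nabla u\cdot\nabla\zeta\, .
\]
By \eqref{e:basic} and \eqref{e:tested}, this yields
\[
\alpha^2\leq\tfrac{n-1}{n}(\alpha+\beta)^2+2\alpha\beta+\beta^2\, .
\]
Since $\frac{n-1}{n}<1$, it follows that $\alpha\leq C\beta$. Now \eqref{e:bochner} is a consequence of \eqref{e:tested} and \eqref{e:sobolev}.
\end{proof}

\subsection{Proof of Proposition \ref{p:separation}}
We rescale so that $r=1$ and run an iteration of De Giorgi type, in which harmonic replacement alternates with truncation. Let
\[
\Omega_j:=B_{1+2^{-j}}(q)\, ,\qquad T(t):=\min\{1,\max\{0,3t-1\}\}\, ,\qquad\varphi_0:=\varphi\, .
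\]
Given $\varphi_j\in W^{1,2}(\Omega_j)$ with values in $[0,1]$, let $v_j$ be the harmonic function on $\Omega_j$ with $v_j-\varphi_j\in W_0^{1,2}(\Omega_j)$. Define $\varphi_{j+1}:=T\circ v_j$ on $\Omega_{j+1}$, and set
\[
a_j:=\int_{\Omega_j}\big(|\nabla\varphi_j|^2+\varphi_j(1-\varphi_j)\big)\, ,\qquad S_j:=\Omega_{j+1}\cap\{\tfrac13<v_j<\tfrac23\}\, .
\]
Because $v_j$ is harmonic, $\|\nabla v_j\|_2^2+\|\nabla(v_j-\varphi_j)\|_2^2=\|\nabla\varphi_j\|_2^2$. Together with \eqref{e:sobolev}, this gives
\begin{equation}\label{e:replacement}
\|\nabla v_j\|_2^2\leq a_j\qquad\text{and}\qquad\|v_j-\varphi_j\|_{2^*}^2\leq Ca_j\, .
\end{equation}
Fix a cutoff $\zeta$ with values in $[0,1]$ and compact support in $\Omega_j$, such that $\zeta=1$ on $\Omega_{j+1}$ and $|\nabla\zeta|\leq2^{j+2}$.

\medskip

\textbf{Step 1: Decay of $a_j$.} The function $\psi_j:=\min\{\varphi_j,1-\varphi_j\}$ satisfies $\psi_j^2\leq\varphi_j(1-\varphi_j)$ and $|\nabla\psi_j|=|\nabla\varphi_j|$. Thus $\|\zeta\psi_j\|_{2^*}^2\leq C4^ja_j$ by \eqref{e:sobolev}. On $S_j$ we have $\psi_j+|v_j-\varphi_j|\geq\frac13$, so \eqref{e:replacement} implies
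\[
|S_j|\leq(C4^ja_j)^{\frac{n}{n-2}}\, .
\]
Lemma \ref{l:bochner} and \eqref{e:replacement} give $\|\zeta|\nabla v_j|\|_{2^*}^2\leq C4^ja_j$. By H\"older's inequality,
\[
a_{j+1}\leq9\int_{S_j}|\nabla v_j|^2+|S_j|\leq C4^ja_j\,|S_j|^{\frac2n}+|S_j|\leq C(4^ja_j)^{\frac n{n-2}}\, .
\]
If $a_j\leq2^{-nj}a$, the right-hand side is at most $Ca^{\frac2{n-2}}2^{-nj}a$. Choosing $a_*\leq1$ small enough, we obtain by induction
\begin{equation}\label{e:decay}
a_j\leq2^{-nj}a\qquad\text{for every }j\geq0\, .
\end{equation}

\medskip

\textbf{Step 2: Convergence.} At a point where $\psi_j<\frac16$ and $|v_j-\varphi_j|<\frac16$, the value of $\varphi_{j+1}$ is whichever of $0$ and $1$ is nearer to $\varphi_j$. There $|\varphi_{j+1}-\varphi_j|=\psi_j$. At all other points we use $|\varphi_{j+1}-\varphi_j|\leq1$. Hence, on $\Omega_{j+1}$,
\[
|\varphi_{j+1}-\varphi_j|\leq6\psi_j+(6|v_j-\varphi_j|)^{2^*}\, .
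\]
Since $\psi_j\leq2\varphi_j(1-\varphi_j)$ and $a_j\leq 1$, the integral of the right-hand side is at most $Ca_j$.

By \eqref{e:decay}, the functions $\varphi_j$ therefore converge in $L^1(B_1(q))$ to a function $\varphi_\infty$ with $\int_{B_1(q)}|\varphi-\varphi_\infty|\leq Ca$. Moreover $\nabla\varphi_\infty=0$ and $\varphi_\infty(1-\varphi_\infty)=0$. An intrinsic ball is connected, so either $\varphi_\infty\equiv0$ or $\varphi_\infty\equiv1$.
\qed

\section{Proof of the Propagation Theorem}\label{s:propagation}

Let $\gamma$ be as in Lemma \ref{l:allard} and set $\Lambda:=8\gamma^{-2}$. We take $R>2\Lambda$ large and put
\[
\eta:=e^{-R}\, .
\]
In this section $o(1)$ denotes any quantity whose absolute value is bounded by a function of $n$ and $R$ alone which tends to $0$ as $R\to\infty$. We will show that the hypotheses of Theorem \ref{t:propagation} imply
\begin{equation}\label{e:goal}
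|B_\Lambda(q)|\leq\omega_n\Lambda^n+o(1)\, .
\end{equation}
For $R=R(n)$ large enough, Lemma \ref{l:allard} then gives $|A|\leq\frac18$ on $B_{\gamma\Lambda}(q)\supset B_8(q)$, and the theorem follows.

We write
\[
\Omega:=B_R(q)\, ,\qquad d:=\operatorname{dist}_M(q,\cdot)\, ,\qquad h:=X_{n+1}+2\eta\, ,\qquad\xi:=|X\cdot\nu|\, .
\]
Sets such as $\{|X|<1\}$ are understood as subsets of $\Omega$, and integrals with no domain are over $\Omega$. On $\Omega$ we have $|X|\leq d<R$, $\eta\leq h\leq2R$ and $|X_{n+1}|\leq h$. The horizontal part of $\nu$ has length $|\nabla h|$, so that
\begin{equation}\label{e:xi}
\xi\leq h+|X||\nabla h|\, .
\end{equation}

\subsection{The potential of the central sheet}
Since $h(q)=2\eta$, Lemma \ref{l:harnack} with $r=2$ gives $h+|\nabla h|+|A|\leq C\eta$ on $B_2(q)$. Geodesics from $q$ are then curves of curvature at most $C\eta$ in $\R^{n+1}$, whence $|X|\geq(1-C\eta)d$ on $B_2(q)$. Consider the set
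\[
D:=B_2(q)\cap\{|X|<1\}\, .
\]
It satisfies $B_1(q)\subset D\subset B_{1+C\eta}(q)$. In particular $|X|=1$ on $\partial D$, and $1-|X|^2\in W_0^{1,2}(D)$. By Lemma \ref{l:allard}, Bishop's volume comparison and \eqref{e:xi},
\begin{equation}\label{e:D}
|D|=\omega_n+o(1)\qquad\text{and}\qquad h+\xi\leq C\eta\ \text{ on }D\, .
\end{equation}

Let $u\in W_0^{1,2}(\Omega)$ be the solution of
\[
-\Delta u=f:=n(n-2)\mathbf 1_D\, .
\]
It belongs to $W^{2,2}_{\mathrm{loc}}(\Omega)$. As in the comparison theorems of Cheng, Li and Yau (\cite{CLY}), we compare $u$ with the restriction to $M$ of the Euclidean potential, namely
\[
U:=\begin{cases}\frac n2-\frac{n-2}2|X|^2&\text{where }|X|\leq1\, ,\\[2pt] |X|^{2-n}&\text{where }|X|\geq1\, .\end{cases}
\]
This function is positive and of class $C^{1,1}$. From \eqref{e:basic} we compute
\begin{equation}\label{e:laplacian-U}
-\Delta U=\begin{cases}n(n-2)&\text{where }|X|<1\, ,\\ n(n-2)\,\xi^2|X|^{-n-2}&\text{where }|X|>1\, .\end{cases}
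\end{equation}
The level sets of $|X|$ are null, because $\Delta|X|^2=2n$. Therefore $-\Delta U\geq f$, and the maximum principle gives $0\leq u\leq U\leq\frac n2$. Testing the equation with $u$ and with $\min\{u,\sigma\}$, we get
\begin{equation}\label{e:energy}
\int|\nabla u|^2=\int fu\leq C\qquad\text{and}\qquad\int_{\{u<\sigma\}}|\nabla u|^2\leq C\sigma\quad\text{for all }\sigma>0\, .
\end{equation}

We also need the following inequality: if $\Phi$ is smooth and nonnegative on $\overline\Omega$, then
\begin{equation}\label{e:duality}
\int u\,(-\Delta\Phi)\leq\int f\Phi\, .
\end{equation}
To see this, let $\Phi_0\in W_0^{1,2}(\Omega)$ solve $\Delta\Phi_0=\Delta\Phi$. Then $\Phi_0\leq\Phi$ by the maximum principle, and the left-hand side equals $\int\nabla u\cdot\nabla\Phi_0=\int f\Phi_0$.

\subsection{Weighted flatness}
We next turn the one-sided height bound into smallness of $\xi$. Let $\zeta$ be the logarithmic cutoff
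\[
\zeta:=\min\Big\{1,\ \max\Big\{0,\ 1-\frac{\log(d/2)}{\log(R/4)}\Big\}\Big\}\, .
\]
It equals $1$ on $B_2(q)$, vanishes outside $B_{R/2}(q)$, and satisfies $|\nabla\zeta|\leq1$ and $|X||\nabla\zeta|\leq1/\log(R/4)$.

\begin{lemma}\label{l:flatness}
We have
\begin{equation}\label{e:flatness}
\int u\,\xi^2\leq CR^4\eta^{1/2}\qquad\text{and}\qquad\int\zeta^2\xi\,|A||\nabla u|^2=o(1)\, .
\end{equation}
\end{lemma}

\begin{proof}
Let $k:=2R^2-|X|^2$, so that $R^2\leq k\leq2R^2$ and $\Delta k=-2n$. Since $h$ is harmonic,
\[
-\Delta\sqrt h=\frac{|\nabla h|^2}{4h^{3/2}}\qquad\text{and}\qquad-\Delta\sqrt{hk}=\sqrt{hk}\,\Big(\frac nk+\frac14\Big|\nabla\log\frac hk\Big|^2\Big)\geq\frac{\sqrt h}{R}\, .
\]
We insert these two functions in \eqref{e:duality} and use \eqref{e:D} and $h\leq2R$. The result is
\[
\int u|\nabla h|^2\leq CR^{3/2}\eta^{1/2}\qquad\text{and}\qquad\int u\sqrt h\leq CR^2\eta^{1/2}\, .
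\]
By \eqref{e:xi} we have $\xi^2\leq CR^{3/2}\sqrt h+2R^2|\nabla h|^2$, and the first claim follows.

For the second claim, Lemma \ref{l:bochner} and \eqref{e:energy} give
\begin{equation}\label{e:bochner-u}
\big\|\zeta|A||\nabla u|\big\|_2+\big\|\zeta|\nabla u|\big\|_{2^*}\leq C\, .
\end{equation}
By the Cauchy--Schwarz inequality, it is thus enough to show that $\int\zeta^2\xi^2|\nabla u|^2=o(1)$. Let $\sigma:=\eta^{1/4}$ and recall that $\xi\leq R$. On $\{u<\sigma\}$ we use \eqref{e:energy}, and on $\{u\geq\sigma\}$ we use H\"older's inequality and \eqref{e:bochner-u}. With the first claim, this gives
\[
\int\zeta^2\xi^2|\nabla u|^2\leq CR^2\sigma+C\Big(\int_{\{u\geq\sigma\}}\xi^n\Big)^{\frac2n}\leq CR^2\eta^{1/4}+C\big(R^{n+2}\eta^{1/4}\big)^{\frac2n}\, .
\]
Both terms are $o(1)$ because $\eta=e^{-R}$.
\end{proof}

\subsection{The Pohozaev identity}
A priori $u$ could be much smaller than $U$: this is what happens if $M$ has a great deal of volume just outside the central sheet. The identity of Pohozaev (\cite{Poh}) rules this out.

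\begin{lemma}\label{l:pohozaev}
We have $\int_D(U-u)=o(1)$.
\end{lemma}

\begin{proof}
For every Lipschitz tangent field $Y$ with compact support in $\Omega$,
\[
\int(Y\cdot\nabla u)\,\Delta u=\int\Big(\tfrac12|\nabla u|^2\diverg Y-\nabla_{\nabla u}Y\cdot\nabla u\Big)\, .
\]
We take $Y=\zeta^2X^T$. The terms containing $\nabla\zeta$ are at most $3\int|X||\nabla\zeta||\nabla u|^2$ in absolute value, which is $o(1)$ by \eqref{e:energy}. By \eqref{e:basic}, what remains is
\[
-\int f\,X\cdot\nabla u=\frac{n-2}2\int\zeta^2|\nabla u|^2-\int\zeta^2(X\cdot\nu)A(\nabla u,\nabla u)+o(1)\, .
\]
The integral containing $A$ is $o(1)$ by Lemma \ref{l:flatness}, and $\int\zeta^2|\nabla u|^2\leq\int fu$. Dividing by $n(n-2)$, we arrive at
\begin{equation}\label{e:pohozaev}
-\int_DX\cdot\nabla u\leq\frac{n-2}2\int_Du+o(1)\, .
\end{equation}

By \eqref{e:laplacian-U}, the function $U-u$ is harmonic on $D$. Testing with $1-|X|^2\in W^{1,2}_0(D)$ shows that $\int_DX\cdot\nabla(U-u)=0$. As $\nabla U=-(n-2)X^T$ on $D$, inequality \eqref{e:pohozaev} becomes
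\begin{equation}\label{e:u-lower}
2\int_D|X^T|^2\leq\int_Du+o(1)\, .
\end{equation}
On the other hand, the divergence of $(1-|X|^2)X^T$ has integral zero over $D$, that is, $n\int_D(1-|X|^2)=2\int_D|X^T|^2$. Since $U=\frac n2(1-|X|^2)+|X^T|^2+\xi^2$ on $D$, we obtain
\[
\int_DU=2\int_D|X^T|^2+\int_D\xi^2\, .
\]
The last integral is $o(1)$ by \eqref{e:D}. Combining this with \eqref{e:u-lower} and $u\leq U$ proves the lemma.
\end{proof}

\subsection{The quotient of the two potentials}
Define
\[
\phi:=u/U\in W_0^{1,2}(\Omega)\, ,
\]
which takes values in $[0,1]$.

\begin{lemma}\label{l:quotient}
For $m\in\{2,4\}$ and $1\leq\rho\leq2\Lambda$,
\begin{align}
\int_D(1-\phi)&=o(1)\, ,\label{e:phi-D}\\
\int_{\{|X|<2\Lambda\}}|\nabla\phi|^2&=o(1)\, ,\label{e:phi-energy}\\
\int_{\{|X|<\rho\}}\phi^m&=\omega_n\rho^n+o(1)\, .\label{e:phi-mass}
\end{align}
\end{lemma}

\begin{proof}
Since $U\geq1$ on $D$, \eqref{e:phi-D} follows from Lemma \ref{l:pohozaev}.

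Next we integrate the identity $U^2|\nabla\phi|^2=|\nabla u|^2-\nabla U\cdot\nabla(u\phi)$. Using \eqref{e:energy} and \eqref{e:laplacian-U}, we find
\[
\int U^2|\nabla\phi|^2\leq n(n-2)\Big(\int_Du-\int_{\{|X|<1\}}u\phi\Big)\, .
\]
On $D$ we have $u-u\phi=\phi\,(U-u)\leq U-u$, and on $\{|X|<1\}$ we have $u\phi\geq\phi^2$. Lemma \ref{l:pohozaev} therefore gives
\begin{equation}\label{e:picone}
\int U^2|\nabla\phi|^2+\int_{\{|X|<1\}\setminus D}\phi^2=o(1)\, .
\end{equation}
This proves \eqref{e:phi-energy}, because $U\geq(2\Lambda)^{2-n}$ on $\{|X|<2\Lambda\}$. Together with \eqref{e:phi-D} and \eqref{e:D}, it also proves \eqref{e:phi-mass} for $\rho=1$.

For the other values of $\rho$ we use the monotonicity formula with weight $\phi^m$. Let
\[
Z:=\big(\max\{|X|,1\}^{-n}-\rho^{-n}\big)_+X^T\, .
\]
Then $|Z|\leq1$, and $\int\diverg(\phi^mZ)=0$ since $\phi^m\in W_0^{1,2}(\Omega)$. Written out, this says that
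\begin{equation}\label{e:monotonicity}
\rho^{-n}\int_{\{|X|<\rho\}}\phi^m-\int_{\{|X|<1\}}\phi^m=\int_{\{1<|X|<\rho\}}\frac{\phi^m\xi^2}{|X|^{n+2}}+\frac1n\int_{\{|X|<\rho\}}Z\cdot\nabla(\phi^m)\, .
\end{equation}
On $\{|X|<2\Lambda\}$ we have $\phi^m\leq\phi\leq Cu$. The first term on the right is thus $o(1)$ by Lemma \ref{l:flatness}.

To treat the second term, apply \eqref{e:duality} to $\Phi=(1+|X|^2)^{1-\frac n2}$, for which
\[
-\Delta\Phi=n(n-2)(1+\xi^2)(1+|X|^2)^{-1-\frac n2}\, .
\]
We get $\int_{\{|X|<2\Lambda\}}u\leq C$, and hence $\int_{\{|X|<2\Lambda\}}\phi^2\leq C$. Since $|\nabla(\phi^m)|\leq4\phi|\nabla\phi|$, the second term on the right of \eqref{e:monotonicity} is $o(1)$ by \eqref{e:phi-energy} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Conclusion}
Let $\varphi:=\phi^2$. The ball $B_{2\Lambda}(q)$ is contained in $\{|X|<2\Lambda\}$, so \eqref{e:phi-energy} and \eqref{e:phi-mass} give
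\[
\int_{B_{2\Lambda}(q)}\big(\Lambda^2|\nabla\varphi|^2+\varphi(1-\varphi)\big)\leq\int_{\{|X|<2\Lambda\}}\big(4\Lambda^2|\nabla\phi|^2+\phi^2-\phi^4\big)=o(1)\, .
\]
For $R$ large we may apply Proposition \ref{p:separation} with $r=\Lambda$. By \eqref{e:phi-D} and \eqref{e:D},
\[
\int_{B_\Lambda(q)}\varphi\geq\int_D\varphi=\omega_n+o(1)\, ,
\]
and so it is the integral of $1-\varphi$ over $B_\Lambda(q)$ which is $o(1)$. Using \eqref{e:phi-mass} once more, we conclude that
\[
|B_\Lambda(q)|\leq\int_{\{|X|<\Lambda\}}\phi^2+o(1)=\omega_n\Lambda^n+o(1)\, .
\]
This is \eqref{e:goal}, and Theorem \ref{t:propagation} is proved.
\qed

\section{Proofs of the main results}\label{s:final}

\subsection{Proof of Theorem \ref{t:main}}
We may suppose that $n\geq3$ and $r=1$. Write $h:=X_{n+1}$. With $R$ and $\eta$ from Theorem \ref{t:propagation} and $c_0$ from Lemma \ref{l:harnack}, set
\[
\tau:=\frac\eta R\, ,\qquad s_j:=\frac{2^{-j}}{4R}\, ,\qquad\eps':=\min\{\tau,c_0\}\,s_0\, .
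\]
We assume for now only that $h(p)\leq\eps'$.

\medskip

\textbf{Step 1: A point which is flat from below at every scale.} As in Ekeland's variational principle (\cite{Eke}), let $q$ minimize $h+\tau\operatorname{dist}_M(p,\cdot)$ on the compact set $\overline{B_{1/2}(p)}$. Comparing with the value at $p$ and using $h\geq0$, we see that
\[
h(q)\leq h(p)\qquad\text{and}\qquad\operatorname{dist}_M(p,q)\leq\tau^{-1}h(p)\leq s_0\, .
\]
In particular $B_{1/4}(q)\subset B_{1/2}(p)$. By minimality and the triangle inequality,
\begin{equation}\label{e:ekeland}
h(y)-h(q)\geq-\tau\operatorname{dist}_M(q,y)\qquad\text{for all }y\in B_{1/4}(q)\, .
\end{equation}

\medskip

\textbf{Step 2: Induction on the scale.} We claim that for every $j\geq0$
\begin{equation}\label{e:induction}
|A|\leq\frac1{2s_j}\qquad\text{on }B_{4s_j}(q)\, .
\end{equation}
This holds for all large $j$, because $X$ is smooth. Suppose that it holds for some $j\geq1$. Then the immersion $s_j^{-1}(X-X(q))$ satisfies hypothesis (iii) of Theorem \ref{t:propagation}. It satisfies (i) because $Rs_j\leq\frac14$, and it satisfies (ii) by \eqref{e:ekeland}, because $\tau R=\eta$. The conclusion of that theorem is \eqref{e:induction} with $j-1$ in place of $j$. This proves the claim.

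We now use \eqref{e:induction} with $j=0$ to apply Lemma \ref{l:harnack} at $q$, with radius $2s_0$. Since $B_{s_0}(p)\subset B_{2s_0}(q)$ and $h(q)\leq h(p)$, we obtain
\begin{equation}\label{e:small-ball}
h+|\nabla h|+|A|\leq C_1h(p)\qquad\text{on }B_{s_0}(p)\, ,
\end{equation}
for a constant $C_1=C_1(n)\geq1$.

\medskip

\textbf{Step 3: Enlarging the ball.} Fix an integer $N>1/s_0$ and let $\eps_0:=\frac12C_1^{-N}\eps'$. Any $y\in B_{1/2}(p)$ is the last point of a chain $p=p_0,p_1,\dots,p_N=y$ in $B_{1/2}(p)$ whose consecutive points are at distance less than $s_0/2$. Each ball $B_{1/2}(p_i)$ is contained in $B_1(p)$. If $h(p)\leq\eps_0$, we can apply the rescaled form of \eqref{e:small-ball} to these balls in succession, since $h(p_i)\leq C_1^ih(p)\leq\eps'/2$ at each stage. The last application gives \eqref{e:main} at $y$.
\qed

\subsection{Proof of Theorem \ref{t:sheeting}}
Let $M':=X^{-1}(\Bbf_{1/2}\times\R)$ and $p\in M'$. The image of $B_{1/4}(p)$ lies in $\overline\Bbf_{3/4}\times[-\eps,\eps]$, so this ball has compact closure by properness. If $8\eps_1\leq\eps_0$, Theorem \ref{t:main} applies to the vertical translate of $X$ by $\eps$. It gives
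\[
|\nabla X_{n+1}|+|A|\leq C\eps\qquad\text{on }M'\, .
\]
For $\eps_1$ small, $\pi\circ X:M'\to\Bbf_{1/2}$ is therefore a proper local diffeomorphism. Unless $M'$ is empty it is a covering map, and it is trivial because $\Bbf_{1/2}$ is simply connected. So each component is a graph, and the bounds on $Dv$ and $D^2v$ follow from those just displayed.
\qed

\subsection{Proof of Theorem \ref{t:cones}}
We begin with (i). Fix $p\in M$. For all large $r$ the function $X_{n+1}+2\eps_2r$ is nonnegative on $B_r(p)$, and its value at $p$ is at most $3\eps_2r$. The ball has compact closure by completeness. If $3\eps_2\leq\eps_0$, Theorem \ref{t:main} gives $|A|(p)\leq C/r$. Letting $r\to\infty$, we find that $A$ vanishes identically. As $M$ is complete and connected, its image is a hyperplane.

We turn to (ii). Fix $o\in M$. After a translation, which only changes $K$, we have $X(o)=0$. Since the index is finite, the complement of some compact set is stable: otherwise there would be infinitely many functions with disjoint supports violating \eqref{e:stability}.

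Let $p$ be a point for which $s:=\operatorname{dist}_M(o,p)$ is large. Then $B_{s/2}(p)$ has compact closure in the stable part of $M$, and $|X_{n+1}|\leq2\eps_2s$ on it. We apply Theorem \ref{t:main} to the vertical translate of $X$ by $2\eps_2s$. If $\eps_2$ is small enough, we find $\bar s$ such that
\begin{equation}\label{e:ends}
|\nabla X_{n+1}|(p)+s|A|(p)\leq C\eps_2\leq\tfrac12\qquad\text{whenever }s\geq\bar s\, .
\end{equation}

Properness now follows as in \cite{BJM}. Along a minimizing geodesic from $o$, parametrized by arclength $s$, consider $g(s):=\frac12|X|^2$. For $s\geq\bar s$ we have $g''\geq1-|X||A|\geq\frac12$, while $g(\bar s)\geq0$ and $g'(\bar s)\geq-\bar s$. Hence
\[
g(s)\geq\tfrac14(s-\bar s)^2-\bar s\,(s-\bar s)\, ,
\]
and $X$ is proper.

The height bound implies that $\pi\circ X$ is proper as well. By \eqref{e:ends}, outside a compact set it is a local diffeomorphism with Jacobian at least $\frac12$. Over the complement of a large ball of $\R^n$ it is therefore a covering with finitely many sheets. By the area formula, the volume of the subset of $M$ on which $|X|<\rho$ is $O(\rho^n)$ as $\rho\to\infty$.
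\qed

\appendix

\section{Proofs of the lemmas in Section \ref{s:elementary}}\label{s:appendix}

\subsection{Proof of Lemma \ref{l:allard}}
Let $B_t(y)$ have compact closure, and write $d:=\operatorname{dist}_M(y,\cdot)$ and $V(s):=|B_s(y)|$. We test $\diverg(X-X(y))^T=n$ with functions of $d$. By the coarea formula, $V$ is absolutely continuous and
\[
nV(s)=\int_{\{d=s\}}(X-X(y))\cdot\nabla d\ \,d\mathcal H^{n-1}\leq sV'(s)\qquad\text{for almost every }s<t\, .
\]
So $s^{-n}V(s)$ is nondecreasing, and its limit at $0$ is $\omega_n$. This proves the first assertion. Moreover, if $V(s)=\omega_ns^n$ for all small $s$, then $|X-X(y)|=d$ near $y$. In that case the geodesics from $y$ start as straight segments, and $A(y)=0$.

For the second assertion we adapt White's blow-up argument (\cite{Whi}). If it fails, there are counterexamples with $r=1$, centers $q_k$ and parameters $\gamma_k\to0$. Let $y_k$ maximize $(2\gamma_k-\operatorname{dist}(q_k,\cdot))|A|$ on the closure of $B_{2\gamma_k}(q_k)$, and set
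\[
\lambda_k:=|A|(y_k)\, ,\qquad t_k:=\tfrac12\big(2\gamma_k-\operatorname{dist}(q_k,y_k)\big)\, .
\]
Then $\lambda_kt_k\geq(2\gamma_k)^{-1}\to\infty$, and $|A|\leq2\lambda_k$ on $B_{t_k}(y_k)$. By monotonicity,
\[
\omega_n\leq s^{-n}|B_s(y_k)|\leq(1+\gamma_k)(1-2\gamma_k)^{-n}\omega_n\qquad\text{for }s\leq1-2\gamma_k\, .
\]
Dilate by $\lambda_k$ and apply a rigid motion. A neighborhood of $y_k$ of fixed size becomes a minimal graph with uniform $C^2$ bounds, and a subsequence of these graphs converges smoothly. At the center of the limit we have $|A|=1$, whereas all small balls about it have exactly Euclidean volume. This contradicts the previous paragraph.
\qed

\subsection{Proof of Lemma \ref{l:harnack}}
Rescale so that $r=1$. By the curvature bound, every point of $B_1(q)$ has a neighborhood which is a minimal graph over a disk of dimensional radius in its tangent plane, with uniform bounds on all derivatives. In these charts $\Delta h=0$ is a uniformly elliptic equation with uniformly smooth coefficients. The Harnack inequality, applied along a chain of boundedly many charts, and interior estimates give
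\[
h+|\nabla h|+|\nabla^2h|\leq Ch(q)\qquad\text{on }B_1(q)\, .
\]
Finally, $|\nabla^2h|=|\nu_{n+1}||A|$, and $\nu_{n+1}^2=1-|\nabla h|^2\geq\frac12$ when $c_0$ is small.
\qed

\end{document}
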